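\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,array}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Result}[Theorem]{Result}
\newtheorem{Rem}[Theorem]{Remark}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\lt}{\mathscr{L}_T}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cK}{\mathscr{K}}
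\newcommand{\haus}{\mathcal{H}^{d-1}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tE}{\widetilde{\mathscr{E}}}
\newcommand{\CM}{\mathrm{CM}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Exact overcrowding exponents]{Exact overcrowding exponents for the nodal volume of stationary Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a band-limited stationary Gaussian field on $\R^d$ with convex spectrum, we prove that the nodal volume in a dilate $T\Omega$ of a convex body exceeds $\eta T^d$ with probability $\exp(-(I(\eta)+o(1))T^{d+1})$. A corresponding statement holds for a class containing the Bargmann--Fock field. The rate $I(\eta)$ is the infimum of a complex Monge--Amp\`ere energy under a constraint given by zonoids. We determine where it is positive and find its asymptotics, with constants.
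\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Let $X$ be a centered stationary Gaussian field on $\R^d$ with spectral measure $\mu$, and let $\Omega\subset\R^d$ be a convex body. This paper is about the upper tail of the nodal volume
\[
\lt:=\haus\{x\in T\Omega: X(x)=0\},
\]
where $\haus$ is Hausdorff measure. Lakshmi Priya \cite{LP} bounded this tail from above when $d=2$. We find its exact logarithmic asymptotics in every dimension, under either of the following assumptions.
\begin{itemize}
\item[(A1)] The support of $\mu$ is a convex body $K$, and on each compact subset of the interior of $K$, $\mu$ dominates a positive multiple of Lebesgue measure.
\item[(A2)] $\mu$ has a positive continuous density whose logarithm is asymptotic to $-2\|\xi\|^\beta$ as $|\xi|\to\infty$, for some norm $\|\cdot\|$ and some $\beta>1$.
\end{itemize}
Under (A1), put $p:=1$, $V:=0$ on $K$ and $V:=\infty$ off $K$. Under (A2), put $p:=\beta/(\beta-1)$ and $V(\xi):=\|\xi\|^\beta$. In both cases the Legendre transform
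\[
H(y):=V^*(y)=\sup_\xi\,(\xi\cdot y-V(\xi))
\]
is the $p$-th power of a norm. The Bargmann--Fock field, with covariance $e^{-|x|^2/2}$, satisfies (A2) with $V=|\xi|^2/4$, $H=|y|^2$ and $p=2$.

\begin{notations}
Points of $\C^d$ are written $z=x+iy$, and $H(z)$ means $H(y)$. We abbreviate plurisubharmonic to psh, and exclude the constant $-\infty$. A function $u$ is \emph{symmetric} if $u(\bar z)=u(z)$. A holomorphic function is \emph{real} if it is real on $\R^d$.
\begin{enumerate}
\item $\cP$ is the set of symmetric psh functions $u\le H$ on $\C^d$. A symmetric psh function $u$ is \emph{regular} if $u$ and $\nabla_xu$ are locally Lipschitz on $\C^d$. For such $u$ and $x\in\R^d$,
\[
h_x(v):=\lim_{t\downarrow0}\frac{u(x+itv)-u(x)}{t}
\]
is the support function of a compact convex set $K_x(u)=-K_x(u)$; see Section \ref{secidea}.

\item For a compact convex set $L=-L$ with support function $h_L$, let
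\[
\Theta(L):=\frac1\pi\max\Big\{m(\mathbb S^{d-1}):\ \int|v\cdot\theta|\,dm(\theta)\le h_L(v)\text{ for all }v\in\R^d\Big\},
\]
where $m$ runs over positive measures on the sphere. The constraint says that the zonoid generated by $m$ lies in $L$. For regular $u$ and compact $E\subset\R^d$, let
\[
\Lambda_E(u):=\int_E\Theta(K_x(u))\,dx .
\]

\item For a locally bounded psh function $u$, let $\MA(u):=(\frac i\pi\partial\bar\partial u)^d/d!$ be its Monge--Amp\`ere measure. Let $P(\psi)$ be the largest psh function on $\C^d$ below $\psi$. Let $\cG$ be the set of continuous, symmetric, compactly supported $g:\C^d\to[0,\infty)$. For $g\in\cG$ and $u\in\cP$, define
\begin{gather*}
\cE(g):=\int_0^1\!\!\int_{\C^d}g\,d\MA(P(H-tg))\,dt,\\
\cJ(u):=\sup\{\cE(g):g\in\cG,\ g\le H-u\}.
\end{gather*}
\end{enumerate}
\end{notations}

\begin{Theorem}\label{thm1}
Let $d\ge1$ and assume (A1) or (A2). For every $\eta\ge0$,
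\begin{equation}\label{main}
\lim_{T\to\infty}\frac{1}{T^{p(d+1)}}\log\p\big(\lt\ge\eta T^{d-1+p}\big)=-I(\eta),
\end{equation}
where
\[
I(\eta)=I_\Omega(\eta):=\inf\{\cJ(u):u\in\cP\text{ regular},\ \Lambda_\Omega(u)\ge\eta\}.
\]
The function $I$ is finite, convex and continuous. It is positive exactly when $\eta>\eta_c$, where $\eta_c=|\Omega|\Theta(K)$ under (A1) and $\eta_c=0$ under (A2).
\end{Theorem}

In particular, the exponent sees $\mu$ only through $V$. For a band-limited field it depends only on the support of $\mu$. The next two theorems make the exponent explicit in the two extreme regimes.

\begin{Theorem}\label{thm2}
Assume (A2) and let $K_1:=\{V\le1\}$. As $\eta\downarrow0$,
\[
I(\eta)\sim\frac{\beta}{d+\beta}\cdot\frac{|\Omega||K_1|}{(2\pi)^d}\Big(\frac{\eta}{|\Omega|\Theta(K_1)}\Big)^{d+\beta}.
\]
\end{Theorem}

\begin{Theorem}\label{thm3}
Assume (A1) or (A2). Let $\Omega$ be a ball and $\kappa:=\haus(\partial\Omega)/2$. As $\eta\to\infty$, uniformly in $T\ge1$,
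\[
-\log\p\big(\lt\ge\eta T^{d-1+p}\big)\sim\frac{T^{p(d+1)}}{p\,(d+1)!}\Big(\frac\eta\kappa\Big)^{d+1}\log\eta .
\]
\end{Theorem}

Table \ref{table} lists what these results give in the plane.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|l|c|c|}
\hline
&\textbf{Band-limited, (A1)}&\textbf{Bargmann--Fock}\\\hline
Event&$\lt\ge\eta T^2$&$\lt\ge\eta T^3$\\\hline
$-\log\p$ in \cite{LP}&$\gtrsim T^2\eta^2\log\eta$, $\eta\ge C$&$\gtrsim T^4\eta^2\log(\eta T)$, $\eta\ge T^\delta$\\\hline
$-\log\p$ here&$\sim I(\eta)T^3$, $\eta>\mathrm{per}(K)/4$&$\sim I(\eta)T^6$, $\eta>0$\\\hline
$I(\eta)$ for small $\eta$&$0$&$\sim\eta^4/(2\pi^4)$\\\hline
$I(\eta)$ as $\eta\to\infty$&$\sim\eta^3\log\eta/(6\pi^3)$&$\sim\eta^3\log\eta/(12\pi^3)$\\\hline
\end{tabular}
\vskip .3cm
\caption{Overcrowding of nodal length when $d=2$ and $\Omega$ is the unit disc.}\label{table}
\end{table}

\begin{Rem}
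Our assumptions exclude non-convex spectra, and spectra with empty interior such as that of the random plane wave. Under (A1) and for $\eta\le\eta_c$, Theorem \ref{thm1} says only that the decay is slower than $\exp(-cT^{d+1})$ for every $c>0$.
\end{Rem}

\subsection{Prior work \& comparison with our results}
On the line, Basu, Dembo, Feldheim and Zeitouni \cite{BDFZ} proved exponential concentration of the zero count for a class of analytic processes. For compact spectrum, it is shown in \cite{LP} that $n\ge CT$ zeros occur with log-probability of order $-n^2\log(n/T)$. That paper asks whether a change of regime in the style of Jancovici, Lebowitz and Manificat lies between these two results. Feldheim, Feldheim and Priya \cite{FFP} located it at density $A/\pi$, where $A$ is the edge of the spectrum. These papers give orders of magnitude and not exponents.

In the plane, \cite{LP} applies the one dimensional estimate to horizontal and vertical lines. This gives an upper bound for the overcrowding probability, under assumptions weaker than ours, but no lower bound. Table \ref{table} shows that for our fields the true decay has a higher order. Our theorems include $d=1$, but their main content is for $d\ge2$. There we know of no earlier exact exponent in this regime.

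More is known about complex zeros. In one variable we mention the overcrowding estimates of Krishnapur \cite{Kr}, the law of Nazarov, Sodin and Volberg \cite{NSV}, and the exact rates of Zeitouni and Zelditch \cite{ZZ} and of Ghosh and Nishry \cite{GN}. In several variables, Shiffman, Zelditch and Zrebiec \cite{SZZ} proved bounds at speed $N^{d+1}$. The volume of a complex zero set is, up to boundary effects, a continuous functional of $N^{-1}\log|f|$. This fails for a real zero set. So we must also find the largest real zero set compatible with a given limit of $N^{-1}\log|f|$, and show that producing it costs nothing extra. This is the role of $\Lambda$.

We use several ideas from elsewhere. Reducing overcrowding to a small ball event is the strategy of \cite{LP}. The passage between small balls and metric entropy is that of Kuelbs and Li \cite{KL}. The energy enters through a theorem of Berman and Boucksom \cite{BB}. Proposition \ref{sbp} is a weighted relative of Kolmogorov's entropy problem for holomorphic functions, for which see \cite{BN,Fi}. The derivative $h_x$ is modelled on Baran's metric \cite{Ba}, and zonoids are attached to random zero sets in \cite{MS}. Planting a prescribed piece of nodal set by a Gaussian shift goes back to Nazarov and Sodin \cite{NS}, and Gayet and Welschinger \cite{GW} do it with H\"ormander's estimate.

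\subsection{Plan of the paper}
Section \ref{secidea} explains the method and proves the deterministic lemmas on zero sets. Section \ref{secprelim} collects the analytic tools and computes the small ball exponent. Sections \ref{sec1}, \ref{sec2} and \ref{sec3} prove the three theorems, and Section \ref{seccons} derives Table \ref{table}.

\section{Idea of the proof}\label{secidea}
By stationarity we may assume that $0$ is an interior point of $\Omega$. Put
\[
N:=T^p,\qquad f_N(x):=X(Tx),\qquad \Vol(f;E):=\haus(E\cap\{f=0\}).
\]
Then $f_N$ extends to a real entire function, and the event in \eqref{main} is
\[
\cO_N(\eta):=\{\Vol(f_N;\Omega)\ge\eta N\}.
\]
The typical size of $|f_N|$ is $e^{NH}$. We shall see that pushing it down to $e^{Nu}$ has probability about $\exp(-N^{d+1}\cJ(u))$. A function of size $e^{Nu}$ behaves near $x\in\R^d$ like one with frequencies in $NK_x(u)$, and the largest nodal density possible with these frequencies is $N\Theta(K_x(u))$. Optimizing over $u$ gives $I$.

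We write $B_r$ for the closed ball of radius $r$ about $0$ in $\C^d$, and $E_r$ for the closed $r$-neighbourhood in $\R^d$ of a set $E\subset\R^d$. The function $\Theta$ is monotone, positively homogeneous and superadditive under Minkowski addition. It is upper semicontinuous, by compactness of the set of admissible measures. By monotonicity and homogeneity it is continuous at sets with nonempty interior.

\subsection{Upper bound: the size of a function limits its zero set}
For each $r>0$ there are $r'>r$ and $C$ such that every psh function $u$ satisfies
\begin{equation}\label{slice}
\sup_{|y|\le r}\int_{|x|\le r}\big(M-u(x+iy)\big)\,dx\le C\Big(M-\sup_{B_r}u\Big),\qquad M:=\sup_{B_{r'}}u .
\end{equation}
Indeed, the Riesz decomposition bounds the $L^1$ norm of a subharmonic function on a segment by its $L^1$ norm on a larger disc. Doing this in each variable in turn bounds the left side by the $L^1$ norm of $M-u$ on a polydisc. The sub-mean value inequality bounds that norm by the right side.

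A psh function satisfies $(v\cdot\nabla_y)^2u\ge-(v\cdot\nabla_x)^2u$ for $v\in\R^d$. Hence if $u$ is regular, then on each compact set $u+C|y|^2$ is convex in $y$ for some $C$. It follows that $h_x$ exists and is an even support function, and that locally
\begin{equation}\label{semiconvex}
u(x+iy)\ge u(x)+h_x(y)-C|y|^2 .
\end{equation}
Since $\nabla_xu$ is locally Lipschitz, so is $x\mapsto h_x(v)$. Also, $h_x$ is linear in $u$, so $\Lambda_E$ is concave.

From now on $\rho$ is a smooth probability density on $\R^d$ supported in $\{|t|\le r\}$. We convolve in the real directions only: $(u*\rho)(z):=\int u(z-t)\rho(t)\,dt$.

\begin{Lemma}\label{smooth}
If $u$ is symmetric and psh, then $u*\rho$ is regular. If symmetric psh functions $u_k$ converge to $u$ in $L^1_{\rm loc}$, then $\limsup\Lambda_E(u_k*\rho)\le\Lambda_E(u*\rho)$ for every compact $E\subset\R^d$.
\end{Lemma}
\begin{proof}
The function $w:=u*\rho$ is symmetric and psh. By \eqref{slice}, it is locally bounded, together with all its $x$-derivatives. So locally $w+C|y|^2$ is convex in $y$, as one checks on smooth psh functions decreasing to $u$. Bounded convex functions are locally Lipschitz, hence so is $w$. The same holds for $\partial_{x_j}w=u*\partial_j\rho$, because $\partial_j\rho$ is a difference of two nonnegative test functions.

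These bounds are uniform for $w_k:=u_k*\rho$, so $w_k\to w$ locally uniformly. Now \eqref{semiconvex}, with a constant independent of $k$, shows that $K_x(w_k)$ lies in any given neighbourhood of $K_x(w)$ for large $k$. The sets $K_x(w_k)$ are uniformly bounded on $E$. Upper semicontinuity of $\Theta$ and Fatou's lemma finish the proof.
\end{proof}

The next lemma is the link between nodal volume and plurisubharmonic functions.

\begin{Lemma}\label{zonoid}
Let $f\not\equiv0$ be a real entire function, $N>0$ and $w:=(N^{-1}\log|f|)*\rho$. Then $\Vol(f;E)\le N\Lambda_{E_r}(w)$ for every compact $E\subset\R^d$.
\end{Lemma}
\begin{proof}
The real zero set $Z$ of $f$ is rectifiable, with a unit normal $\nu$ almost everywhere. Let $m_x$ be the image under $\nu$ of the measure $\pi N^{-1}\rho(x-x')\,d\haus(x')$ on $Z$.

Fix $x$ and a unit vector $v$, and consider the subharmonic function $s(a+ib):=w(x+(a+ib)v)$. The derivative $\partial_a^2s$ is locally bounded, and $\partial_bs$ jumps by $2h_{x+av}(v)$ across $b=0$. So the restriction of $\Delta s$ to the real axis is $2h_{x+av}(v)\,da$.

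On the other hand, $\Delta s$ is $2\pi/N$ times the average, against $\rho(x-x')\,dx'$, of the zero counting measures of $\zeta\mapsto f(x'+\zeta v)$. Keep only the real zeros and ignore multiplicities. The area formula for the map $(x'',a)\mapsto x''-av$ on $Z\times\R$, whose Jacobian is $|v\cdot\nu|$, gives
\[
2h_{x+av}(v)\ge\frac{2\pi}N\int_Z|v\cdot\nu(x'')|\,\rho(x+av-x'')\,d\haus(x'')
\]
for almost every $a$. Both sides are continuous, so we may take $a=0$. Thus $\int|v\cdot\theta|\,dm_x(\theta)\le h_x(v)$ for all $v$. By the definition of $\Theta$,
\[
\frac1N\int_Z\rho(x-x')\,d\haus(x')\le\Theta(K_x(w)).
\]
Integrate this over $x\in E_r$.
\end{proof}

\subsection{Lower bound: products of sines}
The density $\Theta(L)$ is nearly attained by a product of sines with frequencies in $L$. The nodal volume of such a product survives small perturbations.

\begin{Lemma}\label{sines}
Let $Q$ be a cube, let $\theta_1,\dots,\theta_k$ be pairwise non-parallel unit vectors, and let $a_1,\dots,a_k>0$. Suppose that $F_n$ are continuous real-valued functions and that $F_n(x)-\prod_l\sin(na_l\theta_l\cdot x)\to0$ uniformly on $Q$. Then
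\[
\liminf_{n\to\infty}n^{-1}\Vol(F_n;Q)\ge|Q|\sum_la_l/\pi .
\]
\end{Lemma}
\begin{proof}
Fix a small $\sigma>0$. Let $\Gamma_l$ be the set of points of $Q$, at distance at least $\sigma$ from $\partial Q$, where the $l$-th sine vanishes and all the others have modulus at least $\sigma$. It lies in a union of parallel hyperplanes with spacing $\pi/(na_l)$. Each of the other sines removes a fraction $O(\sigma)$ of this union. So $\haus(\Gamma_l)\ge n(|Q|a_l/\pi-C\sigma)$ for large $n$.

For $x\in\Gamma_l$ consider the segment $\{x+t\theta_l:|t|\le\sigma/(4n\max a_j)\}$. On it the $l$-th sine has modulus at most $\sigma/4$, and the others at least $3\sigma/4$. Hence all these segments are disjoint. At the two ends of a segment the product has opposite signs and modulus at least $c(\sigma)>0$. So for large $n$, $F_n$ vanishes on every segment. Orthogonal projection onto a hyperplane does not increase $\haus$, and therefore $\Vol(F_n;Q)\ge\sum_l\haus(\Gamma_l)$. Let $\sigma\to0$.
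\end{proof}

In Section \ref{sec1} we put one such product on each cube of a fine grid in $\Omega$, with amplitude close to $e^{Nu}$. We glue the pieces into one element of the Cameron--Martin space of $f_N$. The field stays close to this element with about the probability of a centered small ball.

\section{Preliminaries}\label{secprelim}
\subsection{Gaussian estimates}
The covariance of $f_N$ is $\int e^{iN\xi\cdot(x-x')}d\mu_N(\xi)$, where $\mu_N$ is the image of $\mu$ under $\xi\mapsto T^{1-p}\xi$. Let $\mu_N'$ be the density of its absolutely continuous part, and let $D$ be the interior of $\{V<\infty\}$. Either assumption gives, as $N\to\infty$,
\begin{equation}\label{laplace}
\E|f_N(z)|^2=\int e^{2N\xi\cdot y}d\mu_N\le e^{2N(H(y)+o(1))},\qquad\mu_N'(\xi)\ge e^{-2N(V(\xi)+o(1))},
\end{equation}
locally uniformly in $z\in\C^d$ and $\xi\in D$. For (A2) this uses $V(T^{p-1}\xi)=NV(\xi)$.

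The sub-mean value inequality on small balls now gives $\E\sup_U|f_N|e^{-NH}\le e^{o(N)}$ for compact $U\subset\C^d$. By the Borell--TIS inequality, for each $\ep>0$ and large $N$,
\begin{equation}\label{growth}
\p\big(|f_N|\le e^{N(H+\ep)}\text{ on }U\big)\ge1-\exp(-e^{\ep N}).
\end{equation}

Let $\|\cdot\|_{\CM}$ be the Cameron--Martin norm of $f_N$.

\begin{Result}[Anderson; Cameron--Martin, see \cite{KL}]\label{gauss}
Let $\|\cdot\|$ be a continuous seminorm on real entire functions. For every such function $h$,
\[
e^{-\|h\|_{\CM}^2/2}\,\p(\|f_N\|\le1)\le\p(\|f_N-h\|\le1)\le\p(\|f_N\|\le1).
\]
This has two consequences.
\begin{itemize}
\item[(i)] If a set of probability at least $1/2$ is covered by $k$ sets of diameter at most $1$, then $\p(\|f_N\|\le1)\ge1/(2k)$.
\item[(ii)] If $k$ functions with $\|h\|_{\CM}\le1$ are at mutual distances greater than $2$, then $\p(\|f_N\|\le1)\le\sqrt e/k$.
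\end{itemize}
\end{Result}

Given a compact $S\subset\C^d$, a \emph{window} for $S$ is a function $\phi(z)=\int e^{i\xi\cdot z}b(\xi)\,d\xi$ with $|\phi-1|\le1/2$ on $S$. Here $b$ is a smooth even probability density with small support. If $F=\sum_jc_je^{iN\xi_j\cdot z}$ is real, then the spectral description of the Cameron--Martin space gives
\begin{equation}\label{cm}
\|\phi F\|_{\CM}^2\le\int\Big|\sum_jc_jN^db(N(\xi-\xi_j))\Big|^2\frac{d\xi}{\mu_N'(\xi)} .
\end{equation}

\subsection{Periodic models}
A \emph{model} consists of a positive integer $q$ and a finite set $\Xi=-\Xi\subset D\cap q^{-1}\Z^d$ that contains $0$ and spans $\R^d$. Put
\[
\Pi:=\operatorname{conv}\Xi,\qquad\tH(y):=\max_{\xi\in\Xi}(\xi\cdot y-V(\xi)),
\]
so that $0\le\tH\le H$. We fix a sequence of models with $q\to\infty$ and $\tH\to H$ locally uniformly. A \emph{fine} model is a sufficiently late term of this sequence.

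Periodic means $2\pi q$-periodic in each $x_j$, and the \emph{cell} is $\{z:\max_j|x_j|<\pi q\}$. For $g\in\cG$ supported in the cell, $g^\sharp$ is its periodic extension. Let $W_n$ be the space of real trigonometric polynomials with frequencies in $n\Pi\cap q^{-1}\Z^d$. Its dimension is $O(n^d)$. Define
\begin{gather*}
A_n(g):=\{F\in W_n:|F|\le e^{n(\tH-g^\sharp)}\text{ on }\C^d\},\\
\tE(g):=\int_0^1\!\!\int g\,d\MA(P(\tH-tg^\sharp))\,dt .
\end{gather*}

Let $n=\lfloor N\rfloor$ and $F\in A_n(0)$. Shifting the contour shows that the coefficient of $e^{iN\xi\cdot z}$ in $F$ has modulus at most $e^{-NV(\xi)}$, and only $\xi\in\Pi$ occur. Since $V$ is Lipschitz near $\Pi$, \eqref{laplace} and \eqref{cm} give
\begin{equation}\label{cmball}
\sup\{\|\phi F\|_{\CM}:F\in A_{\lfloor N\rfloor}(0)\}\le e^{o(N)} .
\end{equation}

\begin{Result}[\cite{BB}, Theorems A and B]\label{bb}
For a fixed model, the functional $\tE$ is convex, and
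\[
\lim_{n\to\infty}\frac1{n^{d+1}}\log\frac{\vol A_n(0)}{\vol A_n(g)}=\tE(g).
\]
\end{Result}

We explain how this follows from \cite{BB}. Let $L$ be a big line bundle on a compact complex manifold of dimension $d$, and let $\mathcal B_n(\psi)\subset H^0(nL)$ be the unit ball of the sup norm defined by a continuous weight $\psi$. The two theorems say that $(2n^{d+1})^{-1}\log(\vol\mathcal B_n(\psi)/\vol\mathcal B_n(\psi_0))$ converges. They also say that the limit is a concave, G\^ateaux differentiable function of $\psi$, with derivative $\MA(P\psi)$ in our normalization.

The lattice polytope $q\Pi$ defines a big, globally generated line bundle $L$ on a smooth projective toric compactification of $\C^d/2\pi q\Z^d$, with $H^0(nL)=W_n\otimes\C$. The functions $\tH-tg^\sharp$ are continuous weights on $L$. By symmetry, the complex unit ball $\mathcal B$ and its real part $A$ satisfy $\frac12(A+iA)\subset\mathcal B\subset A+iA$. So $\log\vol\mathcal B=2\log\vol A+O(n^d)$, which gives Result \ref{bb}.

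\begin{Lemma}\label{dbar}
Fix a model and a symmetric, periodic, locally Lipschitz psh function $v\le\tH$. Let $\chi:\C^d\to[0,1]$ be smooth and symmetric, with compact support in the cell. Let $S$ be a compact subset of the interior of $\{\chi=1\}$. There are constants $n_0\in\mathbb N$ and $C$ with the following property. Suppose that $n\in\mathbb N$, $\ep\ge0$, and $f$ is holomorphic near $\supp\chi$, with $f(\bar z)=\overline{f(z)}$ and
\[
|f|\le e^{n(\tH+\ep)}\text{ on }\supp\chi,\qquad|f|\le e^{nv}\text{ on }\supp\nabla\chi .
\]
Then some $F\in W_{n+n_0}$ satisfies
\[
|F|\le Cn^de^{(n+n_0)\tH+n\ep}\text{ on }\C^d,\qquad|F-f|\le Cn^de^{nv}\text{ on }S.
\]
\end{Lemma}
\begin{proof}
H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} concerns a psh function $\psi$ and a $\bar\partial$-closed $(0,1)$-form $\alpha$ on a pseudoconvex domain. It solves $\bar\partial b=\alpha$ with $\int|b|^2e^{-\psi}(1+|w|^2)^{-2}\le\int|\alpha|^2e^{-\psi}$. Apply it on $(\C^*)^d$, in the coordinates $w_j=e^{iz_j/q}$, with $\psi=2nv$ and $\alpha=f\bar\partial\chi$. We get a periodic $b$ such that $\int|b|^2e^{-2nv-C|y|}\le C$, the integral being over the cell.

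The function $F:=\chi f-b$, extended periodically, is entire. Apply the sub-mean value inequality on balls of radius $c/n$, to $F$ everywhere and to $b$ near $S$. This gives $|F|\le Cn^de^{n(\tH+\ep)+C|y|}$ and the stated bound on $S$. Choose $n_0$ so that $C|y|-n_0\tH$ is bounded above. The growth bound then forces the frequencies of $F$ to lie in $(n+n_0)\Pi$. Finally, replace $F(z)$ by $(F(z)+\overline{F(\bar z)})/2$.
\end{proof}

\subsection{Envelopes and energy}
We use the following standard facts; see \cite{De,Ho2}.
\begin{itemize}
\item A sequence of psh functions that is locally bounded above has a subsequence that either converges in $L^1_{\rm loc}$ to a psh function $u$, or tends to $-\infty$ locally uniformly. In the first case, if $\psi$ is continuous and $u<\psi$ on a compact set, then eventually $u_k<\psi$ there (Hartogs' lemma).
\item $\MA$ is weakly continuous under locally uniform convergence (Bedford--Taylor). Its mass on a compact set is bounded in terms of the sup norm on a neighbourhood (Chern--Levine--Nirenberg).
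\item A psh function of $y$ alone is a convex function $\psi$. Its measure $\MA(\psi)$ is $(2\pi)^{-d}dx$ times the measure $E\mapsto|\partial\psi(E)|$ in $y$.
\end{itemize}

The following choice of parameters lets us pass from local to global objects. Given a compact $S\subset\C^d$, $M>0$ and $\ep\in(0,1/2)$, put
\[
U:=\{|x|\le R',\ |y|\le R\},\quad U':=\{|x|<R'-1,\ |y|<R-1\},\quad\gamma(z):=\ep R^{-2}\,z\cdot z.
\]
Since $\re\gamma=\ep R^{-2}(|x|^2-|y|^2)$, we can take first $R$ and then $R'$ so large that $S\subset U'$ and
\begin{equation}\label{patch}
|\gamma|\le\ep\text{ on }S,\quad\re\gamma\ge-\ep\text{ on }U,\quad(1-\ep)H-\re\gamma\le H-M-1\text{ on }U\setminus U'.
\end{equation}

\begin{Lemma}\label{local}
Let $H_k$ be convex functions of $y$, and let $\psi_k$ be continuous with $H_k-M\le\psi_k\le H_k$. If $H_k\to H$ and $\psi_k\to\psi$ locally uniformly, then $P(\psi_k)\to P(\psi)$ locally uniformly.
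\end{Lemma}
\begin{proof}
Fix $S$ and $\ep$, and use \eqref{patch}. For large $k$, both $|H_k-H|$ and $|\psi_k-\psi|$ are at most $\ep$ on $U$. Since $\psi\ge-M$, the psh function $v:=(1-\ep)P(\psi)-\re\gamma-(M+3)\ep$ is at most $\psi_k$ on $U$. It is less than $H_k-M$ on $U\setminus U'$. So the function equal to $\max(v,H_k-M)$ on $U$ and to $H_k-M$ elsewhere is a psh minorant of $\psi_k$. This gives $P(\psi_k)\ge P(\psi)-C\ep$ on $S$, where $C$ depends only on $S$ and $M$. The same argument applies with $(\psi,H)$ and $(\psi_k,H_k)$ exchanged.
\end{proof}

\begin{Lemma}\label{energy}
\begin{itemize}
\item[(a)] $\tE(g)\to\cE(g)$ along the sequence of models. The functional $\cE$ is convex, nondecreasing and invariant under real translations. It is continuous under uniform convergence with supports in a fixed compact set.
\item[(b)] The functional $\cJ$ is convex on $\cP$. Moreover $\cJ(u*\rho)\le\cJ(u)$ and $\cJ(u)\ge\int(H-u)\,d\MA(H)$.
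\item[(c)] For $\lambda>0$, the map $u\mapsto u^\lambda:=\lambda^{-p}u(\lambda\,\cdot)$ preserves $\cP$ and regularity, and
\[
\cJ(u^\lambda)=\lambda^{-p(d+1)}\cJ(u),\qquad\Lambda_\Omega(u^\lambda)=\lambda^{1-p-d}\Lambda_{\lambda\Omega}(u).
\]
\end{itemize}
\end{Lemma}
\begin{proof}
(a) Convergence and continuity follow from Lemma \ref{local}, the properties of $\MA$, and dominated convergence in $t$. Convexity and monotonicity hold for $\tE$ by Result \ref{bb}, and pass to the limit. Translation invariance is clear.

(b) The function $H-u$ is lower semicontinuous, so there are $g_k\in\cG$ increasing to it. If $g\in\cG$ and $g\le H-u$, then $\min(g,g_k)\to g$ uniformly by Dini's theorem. Hence $\cE(g_k)\to\cJ(u)$ for every such sequence $g_k$. Convexity of $\cJ$ now follows from that of $\cE$. Next, $g_k*\rho$ increases to $H-u*\rho$, and $\cE(g_k*\rho)\le\cE(g_k)$ by (a). Finally, the convex function $t\mapsto\cE(tg)$ has derivative $\int g\,d\MA(H)$ at $0$. So $\cE(g)\ge\int g\,d\MA(H)$.

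(c) This is a change of variables, using $H^\lambda=H$.
\end{proof}

\subsection{Small ball probability}

\begin{Prop}\label{sbp}
For $g\in\cG$ and every compact $S\supset\supp g$,
\[
\lim_{N\to\infty}N^{-(d+1)}\log\p\big(|f_N|\le e^{N(H-g)}\text{ on }S\big)=-\cE(g).
\]
\end{Prop}
\begin{proof}
Write $\|f\|:=\sup_S|f|e^{-N(H-g)}$ and fix a small $\ep>0$.

\emph{Upper bound.} Take a fine model, so that $S$ lies in the cell and $H-\tH\le\ep$ on $S$. Let $n=\lfloor N\rfloor$ and $g_\ep:=(g-4\ep)_+$. Choose a maximal family $F_1,\dots,F_k\in A_n(0)$ such that for $i\ne j$ we have $|F_i-F_j|>e^{n(\tH-g+4\ep)}$ somewhere on $S$. By maximality, the sets $F_i+2A_n(g_\ep)$ cover $A_n(0)$. So
\[
k\ge2^{-\dim W_n}\vol A_n(0)/\vol A_n(g_\ep).
\]
Let $\phi$ be a window for $S$. For large $N$, the functions $e^{-\ep N}\phi F_i$ have Cameron--Martin norm at most $1$ by \eqref{cmball}, and their mutual $\|\cdot\|$-distances exceed $2$. By Results \ref{gauss}(ii) and \ref{bb}, the upper limit is at most $-\tE(g_\ep)$. Refine the model and then let $\ep\to0$.

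\emph{Lower bound.} Use \eqref{patch} with $M:=1+\max g$. Take a fine model, so that $U$ lies in the cell and $H-\tH\le\ep$ on $U$. Let $\chi$ be a symmetric cutoff supported in $U$ and equal to $1$ on $U'$, and let $n:=\lceil N/(1-\ep)\rceil$.

By \eqref{growth}, the event $G:=\{|f_N|\le e^{N(H+\ep)}\text{ on }U\}$ has probability at least $1/2$ for large $N$. On $G$, the function $f:=e^{-\ep N-n\gamma}f_N$ satisfies $|f|\le e^{n(\tH+2\ep)}$ on $U$ and $|f|\le e^{n(\tH-M)}$ on $U\setminus U'$. Apply Lemma \ref{dbar} with $v=\tH-M$, and put $n':=n+n_0$. For large $N$ we obtain
\[
F\in e^{3\ep n'}A_{n'}(0),\qquad|F-f|\le Cn^de^{n(\tH-M)}\text{ on }S.
\]

Fix $\chi_S\in\cG$ equal to $1$ on $S$, and put $\tilde g:=g+C_1\ep\chi_S$. We may assume that $\supp\tilde g$ lies in the cell. By the usual volume argument, $A_{n'}(0)$ is covered by
\[
k\le3^{\dim W_{n'}}\vol A_{n'}(0)/\vol A_{n'}(\tilde g)
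\]
translates of $A_{n'}(\tilde g)$. Suppose that two realizations of $f_N$ in $G$ have $e^{-3\ep n'}F$ in the same translate. Then on $S$ they differ by at most
\[
2e^{\ep N+\ep n}\Big(e^{n'(\tH-\tilde g+3\ep)}+Cn^de^{n(\tH-M)}\Big).
\]
We have $N\le n\le n'\le(1+3\ep)N$ for large $N$. So this is at most $e^{N(H-g)}$, provided that $C_1$ is a large constant depending only on $g$ and $S$, and $\ep$ is small. Thus $G$ is covered by $k$ sets of $\|\cdot\|$-diameter at most $1$. By Results \ref{gauss}(i) and \ref{bb}, the lower limit is at least $-(1-\ep)^{-d-1}\tE(\tilde g)$. Refine the model and then let $\ep\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}\label{sec1}
The function $I$ is nondecreasing, and $I(0)=0$. It is convex because $\cJ$ is convex and $\Lambda_\Omega$ is concave. The case $\eta=0$ is trivial, so fix $\eta>0$.

\subsubsection*{Upper bound}
By \eqref{growth}, if $\ep_N\to0$ slowly enough, then
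\[
G_N:=\{|f_N|\le e^{N(H+\ep_N)}\text{ on }B_{1/\ep_N}\}
\]
has probability at least $1-\exp(-N^{d+2})$ for large $N$. Consider sequences $N_k^{-1}\log|F_k|$, where $N_k\to\infty$ and $F_k\not\equiv0$ is a realization of $f_{N_k}$ in $\cO_{N_k}(\eta)\cap G_{N_k}$. Let $\cK\subset\cP$ be the set of their psh limits in $L^1_{\rm loc}$. We claim that for $c\ge0$,
\begin{equation}\label{claim}
\cJ(u)>c\text{ for all }u\in\cK\quad\Longrightarrow\quad\limsup_{N\to\infty}N^{-(d+1)}\log\p(\cO_N(\eta))<-c .
\end{equation}

Consider the functions $(g-\delta)_+$, where $\delta>0$ is rational and $g$ runs over a countable uniformly dense subset of $\cG$. Let $g_1,g_2,\dots$ be those among them with $\cE>c$. Some exist, since $\cE$ is unbounded. By continuity of $\cE$, for each $u\in\cK$ there is an $i$ with $g_i<H-u$ on $\supp g_i$. We show that for some $k$ and all large $N$, up to a null set,
\[
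\cO_N(\eta)\cap G_N\subset\bigcup_{i\le k}\{|f_N|\le e^{N(H-g_i)}\text{ on }\supp g_i\}.
\]
If not, there are $N_k\to\infty$ and realizations $F_k$ in the left side that violate the first $k$ of these bounds. Along a subsequence, $N_k^{-1}\log|F_k|$ tends to some $u\in\cK$, or to $-\infty$ locally uniformly. The first case contradicts Hartogs' lemma, and the second contradicts the violation of the bound for $g_1$. Proposition \ref{sbp} now gives \eqref{claim}.

Let $u\in\cK$ and $w:=u*\rho$. Lemmas \ref{zonoid} and \ref{smooth} give
\begin{equation}\label{limitvol}
\Lambda_{\Omega_r}(w)\ge\eta .
\end{equation}
Given $\lambda>1$, choose $r$ with $\Omega_r\subset\lambda\Omega$. By Lemma \ref{energy}, $\Lambda_\Omega(w^\lambda)\ge\lambda^{1-p-d}\eta$ and $\cJ(w^\lambda)\le\cJ(u)$. Letting $\lambda\downarrow1$ gives $\cJ(u)\ge I(\eta-)$. So \eqref{claim} yields
\begin{equation}\label{upper}
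\limsup_{N\to\infty}N^{-(d+1)}\log\p(\cO_N(\eta))\le-I(\eta-).
\end{equation}

\subsubsection*{Lower bound}
Let $u\in\cP$ be regular with $\Lambda_\Omega(u)>\eta$, and let $\delta>0$. For all large $N$ we construct $h_N$ with $\|h_N\|_{\CM}\le1$ such that
\begin{equation}\label{barrier}
|f_N-h_N|\le e^{N(u-\delta)}\text{ on }\Omega\quad\Longrightarrow\quad\Vol(f_N;\Omega)\ge\eta N .
\end{equation}
Result \ref{gauss} and Proposition \ref{sbp} then give, on letting $\delta\to0$,
\begin{equation}\label{lower}
\liminf_{N\to\infty}N^{-(d+1)}\log\p(\cO_N(\eta))\ge-\cE(g)\quad\text{if }g\in\cG\text{ and }g\ge H-u\text{ on }\Omega .
\end{equation}
In the construction, $\ep$ is small in terms of $u$, $\eta$ and $\delta$. In particular we require $(1-\ep)^{d+1}(1-2\ep)\Lambda_\Omega(u)>\eta$.

\emph{Step 1: a periodic potential.} Fix $c>0$ with $c|y|-1\le H$. Let $S$ be a compact neighbourhood of $\Omega$ in $\C^d$, and use \eqref{patch} with $M:=1+\sup_S(H-u)$. Take a fine model, so that $U$ lies in the cell and $H-\tH\le\ep$ on $U$. The psh function
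\[
v_0:=(1-2\ep)u+\ep(c|y|-1)-\re\gamma-2\ep
\]
is at most $\tH$ on $U$, and less than $\tH-M$ on $U\setminus U'$. Let $v$ equal $\max(v_0,\tH-M)$ on $U$ and $\tH-M$ on the rest of the cell, and extend it periodically. Then $v$ is as required in Lemma \ref{dbar}.

On $S$ we have $v=v_0\ge u-C\ep$, where $C$ depends only on $u$ and $S$. The set $K_x(v_0)$ is the Minkowski sum of $(1-2\ep)K_x(u)$ and a ball of radius $\ep c$. In particular $\Theta(K_x(v_0))$ is continuous in $x$. Below, $h_x$ is the support function of $K_x(v_0)$.

\emph{Step 2: local models.} Put $\omega:=\ep^2c/8$. For $x\in\Omega$, multiply an optimal measure for $\Theta(K_x(v_0))$ by $1-\ep/2$, and approximate it by a discrete measure. Since $h_x(y)\ge\ep c|y|$, this gives finitely many $a_l>0$ and pairwise non-parallel unit vectors $\theta_l$ with
\begin{equation}\label{zonotope}
\sum_la_l|\theta_l\cdot y|\le h_x(y)-2\omega|y|,\qquad\sum_la_l\ge\pi(1-\ep)\Theta(K_x(v_0)).
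\end{equation}

Choose a real polynomial $\psi$ with $\psi\ge1$ on $[-1+\ep,1-\ep]^d$, and $\psi\le-1$ on the part of $[-1,1]^d$ outside $Q^0:=(-1+\ep/2,1-\ep/2)^d$. Let $\mathcal Q:=\{|x|_\infty<1,\ |y|_\infty<1\}$. Choose $s>0$ so small that on $\mathcal Q$,
\[
s|\psi(x+iy)-\psi(x)|\le\omega|y|,\qquad s|\psi|\le\omega/4 .
\]

For small $r$, let $x_j$ be the centers of those cubes of a grid of mesh $2r$ that lie in $\Omega$. On the disjoint sets $x_j+r\mathcal Q$, define
\begin{align*}
f(z)&:=E_j(z)\prod_l\sin(na_{j,l}\,\theta_{j,l}\cdot z),\\
E_j(z)&:=\exp\Big(n\Big[v(x_j)+\nabla_xv(x_j)\cdot(z-x_j)+rs\,\psi\Big(\frac{z-x_j}r\Big)\Big]\Big),
\end{align*}
where $a_{j,l}$ and $\theta_{j,l}$ satisfy \eqref{zonotope} at $x_j$. By \eqref{semiconvex} and the regularity of $v_0$,
\[
v(z)\ge v(x_j)+\nabla_xv(x_j)\cdot(x-x_j)+h_{x_j}(y)-C_1r^2\quad\text{on }x_j+r\mathcal Q,
\]
with $C_1$ independent of $r$ and $j$. Since $|\sin\zeta|\le e^{|\operatorname{Im}\zeta|}$, we get
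\[
n^{-1}\log|f(z)|-v(z)\le rs\,\psi\Big(\frac{x-x_j}r\Big)-\omega|y|+C_1r^2 .
\]
For small $r$, the right side is at most $\ep$ everywhere. It is negative if $x\notin x_j+rQ^0$, and also if $|y|_\infty\ge r/2$. On the real cube $Q_j:=x_j+r[-1+\ep,1-\ep]^d$, Taylor's formula gives
\begin{equation}\label{amplitude}
E_j\ge e^{n(v+rs/2)} .
\end{equation}
The sums $\sum_j(2r)^d\Theta(K_{x_j}(v_0))$ converge to $\Lambda_\Omega(v_0)\ge(1-2\ep)\Lambda_\Omega(u)$ as $r\to0$. So we may fix $r$ so small that, in addition,
\begin{equation}\label{riemann}
\sum_j|Q_j|\sum_la_{j,l}/\pi>\eta .
\end{equation}

\emph{Step 3: gluing.} Let $\chi$ be a symmetric cutoff with compact support in $\bigcup_j(x_j+r\mathcal Q)$, equal to $1$ on each set $\{x\in x_j+rQ^0,\ |y|_\infty<r/2\}$. By Step 2, Lemma \ref{dbar} applies to $f$. Take $n=\lfloor N\rfloor-n_0$. For large $N$ we get
\[
F\in e^{2\ep N}A_{\lfloor N\rfloor}(0),\qquad|F-f|\le Cn^de^{nv}\text{ on every }Q_j.
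\]
Let $\phi$ be a window for $S$, and put $h_N:=e^{-3\ep N}\phi F$. Then $\|h_N\|_{\CM}\le1$ for large $N$, by \eqref{cmball}.

Suppose that $|f_N-h_N|\le e^{N(u-\delta)}$ on $\Omega$. As $\ep$ is small compared with $\delta$, we have $|e^{3\ep N}f_N/\phi-F|\le e^{nv}$ on $\Omega$. By \eqref{amplitude},
\[
\Big|\frac{e^{3\ep N}f_N}{\phi E_j}-\prod_l\sin(na_{j,l}\,\theta_{j,l}\cdot x)\Big|\le(Cn^d+1)e^{-nrs/2}\quad\text{on }Q_j .
\]
Lemma \ref{sines} and \eqref{riemann} now prove \eqref{barrier}.

\subsubsection*{Conclusion}
In \eqref{lower}, take for $g$ the product of $H-u$ and a cutoff equal to $1$ on $\Omega$. Then $\cE(g)\le\cJ(u)$, so the lower limit is at least $-I(\eta+)$.

The lower limit is also finite for every $\eta$. To see this, let $r$ be small and consider $u:=(k\log|\sin(cz_1/k)|)*\rho-1$. It is a regular element of $\cP$. Lemma \ref{zonoid}, applied to the zero set $\{x_1=0\}$ in a small ball about $0$, shows that $\Lambda_\Omega(u)\to\infty$ as $k\to\infty$. So \eqref{lower} applies for every $\eta$.

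Comparing with \eqref{upper}, we see that $I$ is finite. A finite, convex, nondecreasing function on $[0,\infty)$ is continuous. This proves \eqref{main}.

It remains to see where $I$ is positive. The set $\partial H(0)$ is $K$ under (A1) and $\{0\}$ under (A2), so $\eta_c=|\Omega|\Theta(\partial H(0))$. Taking $u=H$ shows that $I(\eta_c)=0$.

Let $\eta>\eta_c$, and suppose that some $u\in\cK$ has $\cJ(u)=0$. The image under $\partial H$ of any ball about $0$ contains a ball. Hence $\MA(H)$ charges every neighbourhood of a real point. Since $H-u$ is lower semicontinuous, Lemma \ref{energy}(b) forces $u=0$ on $\R^d$. Then $w=u*\rho$ vanishes on $\R^d$ and $w\le H$, so $K_x(w)\subset\partial H(0)$ for all $x$. This contradicts \eqref{limitvol} when $r$ is small. So \eqref{claim} applies with $c=0$, and $I(\eta)>0$.\qed

\section{Proof of Theorem \ref{thm2}}\label{sec2}
For $\sigma\ge0$, define $a$ by $\Theta(\{V\le a\})=\sigma$, and put
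\[
\Phi(\sigma):=\frac1{(2\pi)^d}\int(a-V)_+\,d\xi=\frac\beta{d+\beta}\cdot\frac{|K_1|}{(2\pi)^d}\Big(\frac\sigma{\Theta(K_1)}\Big)^{d+\beta}.
\]
Lemma \ref{energy}(c) gives $I_\Omega(\lambda^{1-p}\sigma|\Omega|)=\lambda^{-p(d+1)}I_{\lambda\Omega}(\sigma|\lambda\Omega|)$. Also $(1-p)(d+\beta)=d-p(d+1)$. It therefore suffices to prove, for a fixed $\sigma>0$, that
\[
\lambda^{-d}I_{\lambda\Omega}(\sigma|\lambda\Omega|)\to|\Omega|\Phi(\sigma)\qquad\text{as }\lambda\to\infty .
\]

For $g\in\cG$, put $g_\lambda(x+iy):=g(x/\lambda+iy)$ and $\psi_{x,t}(y):=H(y)-tg(x+iy)$. We first show that
\begin{equation}\label{homog}
\lim_{\lambda\to\infty}\lambda^{-d}\cE(g_\lambda)=\frac1{(2\pi)^d}\iint\big(\psi_{x,1}^*(\xi)-V(\xi)\big)\,d\xi\,dx .
\end{equation}
For fixed $x$ and $t$, the functions $(H-tg_\lambda)(\lambda x+\cdot)$ converge locally uniformly to $\psi_{x,t}$. By Lemma \ref{local}, their envelopes converge to $P(\psi_{x,t})$. This function depends only on $y$, so it is the convex envelope $\psi_{x,t}^{**}$. Average over unit cubes, and use the properties of $\MA$ and dominated convergence. We obtain
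\[
\lambda^{-d}\int g_\lambda\,d\MA(P(H-tg_\lambda))\to\frac1{(2\pi)^d}\iint g\big(x+i\nabla\psi^*_{x,t}(\xi)\big)\,d\xi\,dx .
\]
For almost every $\xi$, the supremum defining $\psi^*_{x,t}(\xi)$ is attained only at $\nabla\psi_{x,t}^*(\xi)$. So the last integrand equals $\partial_t\psi^*_{x,t}(\xi)$. Integrating in $t$ gives \eqref{homog}.

\subsubsection*{Upper bound}
Choose $a$ with $\Theta(\{V\le a\})>\sigma$, and let $u(z):=(\max(V,a))^*(y)$. This is a regular element of $\cP$, with $K_x(u)=\{V\le a\}$, and it equals $H$ for large $|y|$. Let $g:=\chi(x)(H-u)$, where $\chi$ is a cutoff with $\mathbf 1_\Omega\le\chi\le1$. By \eqref{lower} and Theorem \ref{thm1}, $I_{\lambda\Omega}(\sigma|\lambda\Omega|)\le\cE(g_\lambda)$. Since $\psi_{x,1}^*\le\max(V,a)$, the limit in \eqref{homog} is at most $|\supp\chi|\,\Phi(\Theta(\{V\le a\}))$. This can be made arbitrarily close to $|\Omega|\Phi(\sigma)$.

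\subsubsection*{Lower bound}
Let $u_\lambda\in\cP$ be regular, with $\Lambda_{\lambda\Omega}(u_\lambda)\ge\sigma|\lambda\Omega|$ and $\cJ(u_\lambda)\le I_{\lambda\Omega}(\sigma|\lambda\Omega|)+1\le C\lambda^d$. We work along an arbitrary sequence $\lambda\to\infty$.

For a unit lattice cube $Q$, let $d_Q$ be the positive part of $-\sup\{u_\lambda(z):x\in Q,\ |y|\le1\}$. Lemma \ref{energy}(b) gives $\sum_Qd_Q\le C\lambda^d$. Applying \eqref{slice} on each cube, we get for every $R$
\[
\sup_{|y|\le R}\int_{|x|\le R\lambda}|u_\lambda(x+iy)|\,dx\le C_R\lambda^d .
\]
Put $w_\lambda:=u_\lambda*\lambda^{-d}\rho(\cdot/\lambda)$ and $Y_\lambda(x,y):=w_\lambda(\lambda x+iy)$. Then $Y_\lambda$ and its $x$-derivatives are locally bounded, uniformly in $\lambda$. Locally, $Y_\lambda+C\lambda^{-2}|y|^2$ is convex in $y$. So a subsequence converges locally uniformly to a function $Y\le H$ that is convex in $y$.

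Put $a(x):=-Y(x,0)\ge0$. If $\xi\in\partial_yY(x,0)$, then $\xi\cdot y-a(x)\le H(y)$ for all $y$, which means that $V(\xi)\le a(x)$. The set $K_x(w_\lambda)$ is a Minkowski average of sets $K_{x'}(u_\lambda)$, so concavity of $\Theta$ gives $\Lambda_{\lambda\Omega_r}(w_\lambda)\ge\Lambda_{\lambda\Omega}(u_\lambda)$. Passing to the limit as in Lemma \ref{smooth},
\begin{equation}\label{avg}
\int_{\Omega_r}\Theta(\{V\le a(x)\})\,dx\ge\sigma|\Omega| .
\end{equation}

If $g\in\cG$ and $g<H-Y$ on $\supp g$, then $\cJ(u_\lambda)\ge\cJ(w_\lambda)\ge\cE(g_\lambda)$ for large $\lambda$. Use \eqref{homog} and let $g$ increase to $H-Y$. Then $\psi_{x,1}^*$ increases to $Y(x,\cdot)^*$, which is at least $\max(V,a(x))$. By \eqref{avg} and Jensen's inequality, along the subsequence,
\[
\liminf\lambda^{-d}\cJ(u_\lambda)\ge\int_{\Omega_r}\Phi\big(\Theta(\{V\le a(x)\})\big)\,dx\ge|\Omega_r|\,\Phi\Big(\frac{\sigma|\Omega|}{|\Omega_r|}\Big).
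\]
The sequence of $\lambda$ and the radius $r$ were arbitrary, so the proof is complete.\qed

\section{Proof of Theorem \ref{thm3}}\label{sec3}
Let $\Omega=\{|x|\le r_0\}$ and $B:=B_{2r_0}$, and let $\phi$ be a window for $B$. For a large parameter $n$, put
\[
m:=\lfloor nN\rfloor,\qquad R:=C_0n^{1/p},
\]
where $C_0$ is a large constant. In this section constants depend neither on $n$ nor on $N\ge1$, and $o(1)$ refers to $n\to\infty$.

For all $N\ge1$, our assumptions give $\E|f_N(z)|^2\le e^{CN(1+|y|^p)}$. They also give $\mu_N'\ge e^{-CN(1+V)}$, on $K/2$ under (A1) and on $\R^d$ under (A2). As in \eqref{growth}, the event
\[
G:=\{|f_N|\le e^{Cm}\text{ on the polydisc of radius }R\}
\]
has probability at least $1-\exp(-e^m)$ for a suitable $C$.

Let $w(z):=(R\sin(z_j/R))_{j\le d}$. This map converges locally uniformly to the identity as $n\to\infty$. If $Q(w)=\sum_{|\alpha|\le m}c_\alpha w^\alpha$ is a real polynomial, then $Q\circ w$ is a trigonometric polynomial with frequencies $N\xi$, where $|\xi|\le n/R$. Under (A1) these $\xi$ lie in $K/4$, and under (A2) they satisfy $V(\xi)\le Cn$. So by \eqref{cm} there is a constant $C_2$ such that
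\begin{equation}\label{poly}
|c_\alpha|\le e^{-C_2m}R^{-|\alpha|}\text{ for all }\alpha\quad\Longrightarrow\quad\|\phi\cdot(Q\circ w)\|_{\CM}\le1 .
\end{equation}

\subsubsection*{The small ball}
We claim that if $a=n\log R+O(n)$, then
\begin{equation}\label{deep}
-\log\p\big(|f_N|\le e^{-aN}\text{ on }B\big)=(1+o(1))\frac{m^{d+1}\log R}{(d+1)!} .
\end{equation}
Note that $e^{-aN}=R^{-m}e^{O(m)}$ and $\sum_{|\alpha|\le m}(m-|\alpha|)\sim m^{d+1}/(d+1)!$.

On $G$, the Taylor coefficient of $f_N$ of index $\alpha$ is at most $e^{Cm}R^{-|\alpha|}$. For fixed $\ep>0$ and large $n$, the terms of degree above $m':=(1+\ep)m$ therefore contribute at most $e^{-aN}/4$ on $B$. Locate each remaining coefficient to within $R^{-m}e^{-Cm}$. This covers $G$ by at most $\prod_{|\alpha|\le m'}e^{Cm}R^{m'-|\alpha|}$ sets, of diameter at most $e^{-aN}$ in the sup norm on $B$. Result \ref{gauss}(i) gives the inequality $\le$ in \eqref{deep}.

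For the other inequality, note that $w(B)$ contains a fixed polydisc. By Cauchy's estimate, $\sup_B|Q\circ w|\ge e^{-Cm}\max|c_\alpha|$. Let each $c_\alpha$ run over a grid of mesh $R^{-m}e^{Cm}$ within the range allowed by \eqref{poly}. We obtain at least $\prod_{|\alpha|\le m}e^{-Cm}R^{m-|\alpha|}$ functions in the Cameron--Martin unit ball, at mutual distances greater than $2e^{-aN}$ on $B$. Result \ref{gauss}(ii) completes the proof of \eqref{deep}.

\subsubsection*{Upper bound}
Take $n=(1-\ep)\eta/\kappa$ and $a=n\log R$. Suppose that $G$ occurs and that $\sup_B|f_N|>e^{-aN}$. Put $u:=N^{-1}\log|f_N|$ and $M(t):=\sup_{B_t}u$. Then $M(R)-M(2r_0)\le a+Cn$. Since $M$ is convex in $\log t$, we get $M(r')-M(2r_0)\le Cn$ for fixed $r'$. Now \eqref{slice} gives $\int_{2\Omega}(M(r')-u)\,dx\le Cn$.

Choose a random line meeting $\Omega$ according to the normalized invariant measure. By Crofton's formula, $\Vol(f_N;\Omega)$ is $\kappa$ times the mean number of zeros of $f_N$ in $\Omega$ on this line. Choose a point $x$ uniformly on the chord that the line cuts from $2\Omega$. The length of this chord is bounded below, so $x$ has a bounded density. By Jensen's formula on the complexified line, in the disc of radius $R/2$ about $x$, the number of zeros is at most $N(M(R)-u(x))/\log(R/6r_0)$. Averaging,
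\[
\Vol(f_N;\Omega)\le\kappa N\,\frac{a+Cn}{\log(R/6r_0)}=(1+o(1))\kappa nN<\eta N .
\]
So $\cO_N(\eta)$ is contained in the union of $G^c$ and the event in \eqref{deep}.

\subsubsection*{Lower bound}
Take $n=(1+\ep)\eta/\kappa$ and $k=\lfloor m/2\rfloor$. Fix $s''<s<s'<r_0$, with $s''$ so close to $r_0$ that $(1+\ep)(s''/r_0)^{d-1}>1$. Put $s_j:=s+j(s'-s)/(k+1)$ and
\[
Q(w):=e^{-C_3m}R^{-m}\prod_{j=1}^k(w\cdot w-s_j^2).
\]
If $C_3$ is large, then $Q$ satisfies \eqref{poly}. On the real spheres $|w|=s_{j+1/2}$, $0\le j\le k$, the signs of $Q$ alternate. Its modulus there is at least $e^{-Cm}R^{-m}$, because $\prod_{i=1}^k(|j+\frac12-i|/(k+1))\ge e^{-Ck}$.

Let $a=n\log R+Cn$ with $C$ large, and suppose that $|f_N-\phi\cdot(Q\circ w)|\le e^{-aN}$ on $B$. For large $n$, the preimages of these spheres in $\Omega$ bound $k$ disjoint shells in $\{s''\le|x|\le r_0\}$. In each shell, $f_N$ vanishes on every ray from the origin. Radial projection onto the sphere of radius $s''$ is $1$-Lipschitz outside that sphere. Hence, for large $n$,
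\[
\Vol(f_N;\Omega)\ge2\kappa k\,(s''/r_0)^{d-1}\ge\eta N.
\]
By Result \ref{gauss}, $\p(\cO_N(\eta))$ is at least $e^{-1/2}$ times the probability in \eqref{deep}.

In both bounds $m\sim(1\pm\ep)\eta N/\kappa$ and $\log R\sim p^{-1}\log\eta$. Letting $\ep\to0$ proves the theorem.\qed

\section{Consequences of Theorems \ref{thm1}--\ref{thm3}}\label{seccons}
\begin{enumerate}
\item \emph{Zonoids.} Integrate the constraint defining $\Theta(L)$ over $v\in\mathbb S^{d-1}$. This bounds $\Theta(L)$ by a multiple of the mean width of $L$, with equality when $L$ is a zonoid. For the unit ball we get $\Theta=\Gamma(\frac{d+1}2)/(\sqrt\pi\,\Gamma(\frac d2))$. For $d=1$ and $K=[-A,A]$, we recover the transition point $A/\pi$ of \cite{FFP}.

\item \emph{The plane.} Every centrally symmetric planar convex set is a zonoid, so $\Theta(L)=\mathrm{per}(L)/4\pi$. The constraint in Theorem \ref{thm1} is then linear in $u$:
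\[
\Lambda_\Omega(u)=\frac1{4\pi}\int_\Omega\int_{\mathbb S^1}h_x(v)\,dv\,dx .
\]
For the Bargmann--Fock field, $K_1$ is the disc of radius $2$ and $\Theta(K_1)=1$. So $I(\eta)\sim\eta^4/(2\pi|\Omega|^3)$ as $\eta\downarrow0$. Taking $|\Omega|=\kappa=\pi$ gives the entries of Table \ref{table}.

\item \emph{Other domains.} Any convex body lies between two balls. Hence Theorem \ref{thm3} holds for every $\Omega$ with $\asymp$ in place of $\sim$. In the setting of \cite{LP}, where $\Omega=[0,1]^2$, assumption (A1) gives
\[
-\log\p(\lt\ge nT)\asymp n^3\log(n/T)\qquad\text{for }T\ge1\text{ and }n\ge CT .
\]
\end{enumerate}

\end{document}
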